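\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Energy supercritical waves in two space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Large smooth solutions of the defocusing wave equation
$$
\partial_t^2u-\Delta u+f(u)=0\quad\mbox{in}\quad\R_t\times\R^2_x
$$
are known to be global for power nonlinearities and for $f(u)=ue^{u^2}$, the limiting growth in the Moser--Trudinger inequality. We remove the restriction on growth. Global well-posedness holds in $H^s\times H^{s-1}$, $s>1$, for every entire nonlinearity $f(u)=\sum a_j|u|^{2j}u$ with $a_j\geq0$, and for a larger class of convex potentials. There is no assumption of smallness or symmetry. For entire nonlinearities without cubic term, we also prove uniform bounds in time and scattering.
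\end{abstract}

\maketitle
\tableofcontents

\section{How fast may a defocusing nonlinearity grow on $\R^2$?}

The subject of this paper is the Cauchy problem
\begin{equation}\label{NLW}
\left\{
\begin{array}{l}
\partial_t^2u-\Delta u+f(u)=0,\qquad u:(-T_*,T^*)\times\R^2\longrightarrow\C,\\
(u,\partial_tu)(0)=(u_0,u_1).
\end{array}\right.
\end{equation}
We identify $\C$ with $\R^2$, write $a\cdot b=\mathrm{Re}(a\bar b)$, and assume that
\begin{equation}\label{hyp}
f=\nabla F,\quad F(u)=G(|u|)\ \mbox{ is smooth and convex},\quad F(0)=0,\quad F\not\equiv0.
\end{equation}
Thus $G'\geq0$ on $[0,\infty)$, $G$ tends to infinity, and $f(u)=G'(|u|)u/|u|$. Real data give real solutions. The main examples are the everywhere convergent series
\begin{equation}\label{entire}
f(u)=\sum_{j\geq0}a_j|u|^{2j}u,\qquad a_j\geq0,
\end{equation}
for which \eqref{NLW} is a Klein--Gordon equation if $a_0>0$. The flow conserves the energy
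\begin{equation}\label{energy}
E(u)=\int_{\R^2}\Big(\frac12|\partial_tu|^2+\frac12|\nabla u|^2+F(u)\Big)dx.
\end{equation}
We prove that no nonlinearity of the form \eqref{entire} produces a singularity from smooth data, however fast it grows.

\subsection{Power nonlinearities and the supercritical problem}
On $\R^d$ with $d\geq3$, the nonlinearity $|u|^{p-1}u$ is energy critical when $p=1+\frac4{d-2}$. The global theory up to this power is classical; see \cite{Jo,SS}. Above it, weak solutions are global \cite{Strauss}, and regularity survives a logarithmic excess for radial solutions in $\R^3$ \cite{Tao1}. Regularity fails in general. Tao \cite{Tao2} found defocusing systems in $\R^3$ with singular solutions. For suitable $d\geq4$ and $p$, blow-up is now known for complex solutions \cite{SWZ1} and for real solutions \cite{CIP,SWZ2}. It also occurs for defocusing Schr\"odinger equations \cite{MRRS,BCGS}.

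\subsection{Exponential growth in two space dimensions}
On $\R^2$ all powers are subcritical. The growth that $H^1$ can control is $e^{c|u|^2}$, by the Moser--Trudinger inequality \cite{Mo,Tr}. Nakamura and Ozawa \cite{NO} treated this growth for small data. Ibrahim, Majdoub and Masmoudi \cite{IMM1} proved global well-posedness for $f(u)=ue^{4\pi u^2}$ up to an explicit energy threshold, above which the flow is unstable in the energy space \cite{IMM2}. Colliander, Ibrahim, Majdoub and Masmoudi \cite{CIMM} obtained the corresponding picture for the Schr\"odinger equation. They suggested that positive results above the threshold could shed light on energy supercritical problems.

Struwe showed that smooth solutions of the wave equation with $f(u)=ue^{u^2}$ are global at every energy, first with radial symmetry \cite{St1} and then without it \cite{St2}. With the cubic term removed, scattering was proved up to the threshold for the Klein--Gordon equation in \cite{IMMN}, and for smooth compactly supported data in the massless case in \cite{Sa,SaSt}.

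These arguments all control the nonlinearity through an inequality of Moser--Trudinger type. If $|u|^{-2}\log F(u)\to\infty$, the potential energy is infinite at some points of every ball of $H^1$, so the problem is supercritical at every energy. To our knowledge, global regularity for general large data was not known for any such $F$, for instance for $f(u)=ue^{|u|^4}$.

\subsection{Statements of results}
Set
$$
h(A):=\log(1+G(A)),\qquad \Lambda(A):=2+\max_{[0,A]}h',
$$
so that
\begin{equation}\label{fF}
|f(u)|\leq\Lambda(A)\,(1+F(u))\qquad\mbox{for }|u|\leq A.
\end{equation}

\begin{defi}
A potential satisfying \eqref{hyp} is {\it admissible} if
\begin{equation}\label{adm}
\liminf_{A\to\infty}\frac{(\log\Lambda(A))^{11}}{h(A)}=0.
\end{equation}
\end{defi}

This condition limits the irregularity of $h$, but not its size. The reason is Borel's classical observation on increasing functions.

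\begin{prop}\label{examples}
Assume \eqref{hyp}. If $Ah'(A)$ is nondecreasing for large $A$, then $F$ is admissible. This is the case if $h$ is convex for large $A$, and for every nonzero nonlinearity \eqref{entire}.
\end{prop}

\begin{proof}
The assumption gives $\Lambda(A)\leq C+Ah'(A)$ for large $A$. Since $\int^\infty h'h^{-2}\,dA$ converges and $\int^\infty dA/A$ does not, $Ah'(A)\leq h(A)^2$ along a sequence tending to infinity. This gives \eqref{adm}. In the case \eqref{entire}, $1+G(e^\sigma)$ is a sum of exponentials in $\sigma$ with nonnegative coefficients. Its logarithm is therefore convex in $\sigma$.
\end{proof}

Examples are $ue^{|u|^{2j}}$ for all $j$, $u\exp(\exp|u|^2)$, and all further iterated exponentials. In fact every continuous function of $|u|$ is dominated at infinity by a series \eqref{entire}.

We shall use two standard facts; see for instance \cite{SS}. Write $\mathcal H^s=H^s(\R^2)\times H^{s-1}(\R^2)$. The first fact follows from $H^s\subset L^\infty$ and the bound $\|f(u)\|_{H^s}\leq C(\|u\|_{L^\infty})\|u\|_{H^s}$.

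\begin{prop}[\sf Local theory]\label{local}
For $s>1$, \eqref{NLW} is locally well-posed in $\mathcal H^s$, on a time interval depending only on the norm of the data. The solution continues as long as it stays bounded. Higher regularity persists, and the speed of propagation is at most one.
\end{prop}

\begin{prop}[\sf Energy flux]
Let $u$ be a smooth solution on a time strip, compactly supported in $x$. Let $\varphi$ be $1$-Lipschitz and $v(x)=u(\varphi(x),x)$. Then, integrating over the set where $v$ is defined,
\begin{equation}\label{flux}
\int\Big(\frac12|\nabla v|^2+F(v)\Big)dx\leq E(u).
\end{equation}
\end{prop}

Our main result is the following.

\begin{thm}[{\sf Global well-posedness}]\label{T1}\quad\\
Let $F$ be admissible and $s>1$. For all $(u_0,u_1)\in\mathcal H^s$, problem \eqref{NLW} has a unique global solution with $(u,\partial_tu)\in{\mathcal C}(\R,\mathcal H^s)$, and
$$
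\|u\|_{L^\infty([-T,T]\times\R^2)}\leq C\big(F,s,T,\|(u_0,u_1)\|_{\mathcal H^s}\big).
$$
For all $u_0,u_1\in{\mathcal C}^\infty(\R^2)$, it has a unique solution in ${\mathcal C}^\infty(\R\times\R^2)$.
\end{thm}

For the behavior at large times we remove the cubic term, as in \cite{IMMN,Sa}.

\begin{thm}[{\sf Uniform bounds and scattering}]\label{T2}\quad\\
Let $f$ be given by \eqref{entire} with $a_1=0$. Then the bound in Theorem \ref{T1} is independent of $T$. Moreover:
\begin{enumerate}
\item[(i)] If $a_0=0$ and $u_0,u_1\in{\mathcal C}_c^\infty$, there are finite energy solutions $u_\pm$ of the free wave equation such that $\|\nabla_{t,x}(u-u_\pm)(t)\|_{L^2}\to0$ as $t\to\pm\infty$.
\item[(ii)] If $a_0>0$ and $(u_0,u_1)\in\mathcal H^s$ with $s>1$, there are finite energy solutions $u_\pm$ of $(\partial_t^2-\Delta+a_0)u_\pm=0$ such that $(u-u_\pm,\partial_tu-\partial_tu_\pm)(t)\to0$ in $\mathcal H^1$ as $t\to\pm\infty$.
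\end{enumerate}
\end{thm}

\begin{rem}
Condition \eqref{adm} fails for some convex $G$ that are nearly piecewise linear, with very rapidly increasing slopes. We do not know whether Theorem \ref{T1} holds for them. Our proof uses the positivity of the fundamental solution, and does not apply to the Schr\"odinger equation.
\end{rem}

The main new ingredient is Lemma \ref{onesided}. Suppose that $|u|\leq A$, and that $u$ points in roughly one direction on a backward light cone of height $R$. Then one component of $f(u)$ has a sign. A hole-filling argument for the Duhamel integral bounds $R^2F(u)$ at the vertex by a fixed power of $N\approx A+\Lambda(A)$. Hence $u$ can be large only if it oscillates by half its size within $O(\log N)$ dyadic scales. The usual logarithmic inequality has to allow about $h(A)$ scales, which is far more. This already proves Theorem \ref{T1} for $ue^{|u|^{2j}}$. For general growth we find, in addition, a long range of scales on which no such oscillation is possible.

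Several ideas come from earlier work. Combining the fundamental solution with the energy flux goes back to J\"orgens \cite{Jo}; see \cite{WY} for powers in two dimensions. Hole filling is Widman's device \cite{Wi} from elliptic regularity. Lemma \ref{osc} is a variant of the logarithmic inequalities of \cite{BW,KT}. From Struwe \cite{St2} we take the use of a dilation identity with a mean subtracted, and the idea that a small angular derivative is enough to improve the critical embedding. The multiplier in Section \ref{massive} is a weighted version of Nakanishi's \cite{Na1}.

\medskip
\noindent{\sf Notation.} Points of spacetime are written $z$ or $\zeta$, with coordinates $(t,x)$. We use polar coordinates $(r,\theta)$ for $x$ and set $S=t\partial_t+r\partial_r$. The closed disc of center $x$ and radius $\ell$ is $B(x,\ell)$, and $B_t=B(0,t)$. We put
$$
\Gamma=\{|x|\leq t\},\qquad K_R=\Gamma\cap\{t\leq R\},\qquad q=t-|x|.
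$$
In the interior of $\Gamma$ let $\rho=\sqrt{t^2-|x|^2}$ and $W=1/(2\pi\rho)$. Both are extended by zero, so $W$ is the fundamental solution. We write $W_b(\zeta)=W(\zeta-b)$, and similarly for other functions.

Fix $F$, $s>1$ and a bound $M_0$ for the $\mathcal H^s$ norm of the data. Put $\gamma=\min(\frac12,\frac{s-1}2)$. By Proposition \ref{local}, there are $E$, $\tau\in(0,1]$ and $A_0\geq1$ such that all the corresponding solutions have energy at most $E$ and satisfy $|u|<A_0$ for $|t|\leq\tau$. Unless stated otherwise, constants, including those in $\lesssim$ and $\approx$, depend only on $F$, $s$ and $M_0$.

\section{Local estimates}

\subsection{Increments of the fundamental solution}
For $g\geq0$ on $\Gamma$, define
$$
[g]:=\sup_{z\in\Gamma}\int_{\R^2}g\big(z+(|y|,y)\big)\,dy.
$$
Foliating $b+\Gamma$ by light cones gives, for $b\in\Gamma$ and $\phi\geq0$,
\begin{equation}\label{foliate}
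\int_{b+\Gamma}\phi(q(\zeta-b))\,g(\zeta)\,d\zeta\leq[g]\int_0^\infty\phi(q)\,dq.
\end{equation}
Let $\Sigma_\delta$ be the disc $\{(2\delta,y):|y|\leq\delta\}$, and let $\langle\cdot\rangle_\delta$ denote the mean over $b\in\Sigma_\delta$.

\begin{lemma}[Kernel estimates]\label{kernel}
{\rm(i)} If $b=(\delta,b')\in\Gamma$ and $R\geq2\delta$, then
\begin{equation}\label{K1}
\int_{\Gamma\cap\{t\geq2\delta\}}|W-W_b|\,t^{1/2}g\,d\zeta\lesssim\delta^{1/2}[g]
\end{equation}
and
\begin{equation}\label{K2}
\int_{K_R}|W-W_b|\,d\zeta\lesssim\delta^{1/2}R^{3/2}.
\end{equation}
{\rm(ii)} Where $q\leq\delta$, we have $W_b=0$ for all $b\in\Sigma_\delta$. Where $q>\delta$, we have
\begin{equation}\label{K3}
\big\langle|W-W_b|\big\rangle_\delta\leq C_0\,\frac\delta q\,W,
\end{equation}
with an absolute constant $C_0$.
\end{lemma}

\begin{proof}
(i) Inside $\Gamma$ we have $W\approx(tq)^{-1/2}$ and $|\nabla_{t,x}W|\lesssim t^{-1/2}q^{-3/2}$. Also
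\begin{equation}\label{qq}
q(\zeta)-2\delta\leq q(\zeta-b)\leq q(\zeta)-q(b).
\end{equation}
For $q\geq4\delta$, the mean value theorem therefore gives
\begin{equation}\label{mvt}
|W-W_b|\lesssim\delta\,t^{-1/2}q^{-3/2}.
\end{equation}
For $q<4\delta$ and $t\geq2\delta$ we use $t^{1/2}W\lesssim q^{-1/2}$ and $t^{1/2}W_b\lesssim q(\zeta-b)^{-1/2}$. Here $W_b$ vanishes unless $0<q(\zeta-b)<4\delta$. Now \eqref{K1} follows from \eqref{foliate}. For \eqref{K2}, take $g=t^{-1/2}{\bf 1}_{t\leq R}$, so that $[g]\lesssim R^{3/2}$, and use $\int_{K_{2\delta}}(W+W_b)\leq4\delta^2$.

(ii) The first assertion follows from the upper bound in \eqref{qq}, since $q(b)\geq\delta$. For $q\geq8\delta$, \eqref{K3} follows from \eqref{mvt}. For $\delta<q<8\delta$ it suffices to show that $\langle W_b\rangle_\delta\lesssim(t\delta)^{-1/2}$. We may assume $t'=t-2\delta>0$. Every circle meets $B(x,\delta)$ in a set of length at most $2\pi\delta$. Hence
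$$
\pi\delta^2\langle W_b\rangle_\delta=\int_{B(x,\delta)}W(t',y)\,dy\leq\frac1{\sqrt{t'}}\int_{B(x,\delta)\cap B_{t'}}\frac{dy}{\sqrt{t'-|y|}}\lesssim\frac{\delta^{3/2}}{\sqrt{t'}}.
$$
This is enough if $t\geq4\delta$. If $t<4\delta$, use $\int_{\R^2}W(t',y)\,dy=t'\leq2\delta$ instead.
\end{proof}

It is convenient to reverse time, so that domains of dependence open upwards. A {\it backward solution of height $T\geq\tau$ and amplitude $A$} is a smooth solution on $[0,T]\times\R^2$ with $|u|\leq A$, whose data at time $T$ belong to ${\mathcal C}_c^\infty$ and have $\mathcal H^s$ norm at most $M_0$.

\begin{defi}
Such a solution is {\it $N$-controlled} if $N\geq A+\Lambda(A)$ and
\begin{equation}\label{incr}
\Big|u(z+b)-u(z)-\int_{K_R}(W-W_b)(\zeta)\,f(u(z+\zeta))\,d\zeta\Big|\leq N\Big(\frac\delta R\Big)^\gamma
\end{equation}
whenever $0<R\leq1$, $z\in[0,T-R]\times\R^2$, $b=(\delta,b')\in\Gamma$ and $\delta\leq R/2$.
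\end{defi}

\begin{lemma}\label{control}
A backward solution of height $T$ and amplitude $A$ is $N$-controlled for all $N\geq A+C(1+T^2)\Lambda(A)$.
\end{lemma}

\begin{proof}
After a translation, which can only decrease $T$, we may take $z=0$. Let $u^{\rm lin}$ be the free wave with the data of $u$ at time $T$. Duhamel's formula gives
$$
u(b)-u(0)=u^{\rm lin}(b)-u^{\rm lin}(0)+\int_{K_T}(W-W_b)f(u)\,d\zeta.
$$
Since $0<\gamma<s-1$, Fourier inversion and the Cauchy--Schwarz inequality give $|u^{\rm lin}(b)-u^{\rm lin}(0)|\lesssim\delta^\gamma$, uniformly in $T$. By \eqref{K1}, the part $t>R$ of the integral is $O(\delta^{1/2}[g])$, where
\begin{equation}\label{gdef}
g=t^{-1/2}|f(u)|\,{\bf 1}_{R<t\leq T}.
\end{equation}
By \eqref{fF} and \eqref{flux}, $[g]\leq R^{-1/2}\Lambda(A)(\pi T^2+E)$.
\end{proof}

Until the end of Section \ref{growth}, $u$ is an $N$-controlled backward solution of amplitude $A$. We assume $N\geq N_0$, where $N_0$ is a sufficiently large constant, and we write
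$$
L:=\log N.
$$

\subsection{The one-sided estimate}

\begin{lemma}[One-sided estimate]\label{onesided}
There is $k=k(\gamma)\geq1$ with the following property. Let $0<R\leq\tau$ and $z\in[0,\tau-R]\times\R^2$. If
\begin{equation}\label{half}
|u-u(z)|\leq\tfrac12|u(z)|\quad\mbox{on }z+K_R,
\end{equation}
then $R^2F(u(z))\leq N^k$.
\end{lemma}

\begin{proof}
Let $\alpha=\min\big(\frac\gamma2,\frac1{1+C_0}\big)$ and $k=9/\alpha$. Put $F_0=F(u(z))$ and suppose that $R^2F_0>N^k$. Define
$$
\omega=\frac{u(z)}{|u(z)|},\qquad\mu(\zeta)=\omega\cdot f(u(z+\zeta)),\qquad\delta_*=RN^{-k/3}.
$$
By \eqref{half}, $\omega\cdot u\geq|u|/3$ on $z+K_R$. Hence
\begin{equation}\label{sign}
|f(u(z+\zeta))|\leq3\mu(\zeta)\qquad\mbox{for }\zeta\in K_R.
\end{equation}
For $\delta_*\leq\delta\leq R/4$ set
$$
P(\delta)=\int_{K_R\cap\{q\leq\delta\}}W\mu\,d\zeta,\qquad Q(\delta)=\int_{K_R\cap\{q>\delta\}}\frac\delta q\,W\mu\,d\zeta.
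$$
Their sum $J(\delta)=\int_{K_R}\min(1,\delta/q)W\mu\,d\zeta$ satisfies $\delta J'=Q$.

\medskip
\noindent{\bf First step:} {\sf Hole filling.}
Take the scalar product of the expression in \eqref{incr} with $\omega$, and average over $b\in\Sigma_\delta$. Since $\mu\geq0$, Lemma \ref{kernel}(ii) gives
$$
P-C_0Q\leq\big\langle|u(z+b)|-|u(z)|\big\rangle_\delta+CN(\delta/R)^\gamma.
$$
The quantity being averaged is at most $N$. It is positive only where $F(u(z+b))\geq F_0$, and this set has area at most $E/F_0$. Since $(R/\delta)^3\leq N^k$, the average is at most
$$
\frac{NE}{\pi\delta^2F_0}\lesssim N^{1-k}\Big(\frac R\delta\Big)^2\leq N\frac\delta R.
$$
We conclude that
\begin{equation}\label{hole}
P(\delta)\leq C_0Q(\delta)+CN(\delta/R)^\gamma.
\end{equation}
Consequently $\alpha J\leq\delta J'+CN(\delta/R)^\gamma$, that is,
\begin{equation}\label{ode}
(\delta^{-\alpha}J)'\geq-CNR^{-\gamma}\delta^{\gamma-\alpha-1}.
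\end{equation}
Where $q>R/4$ we have $W\lesssim1/R$. So \eqref{fF} and the energy bound give $Q(R/4)\lesssim N$, and then $J(R/4)\lesssim N$ by \eqref{hole}. Integrating \eqref{ode} from $\delta_*$ to $R/4$, we obtain
$$
J(\delta_*)\lesssim N(\delta_*/R)^\alpha=N^{-2}.
$$

\noindent{\bf Second step:} {\sf Contradiction with the energy bound.}
Use \eqref{incr} again, now with \eqref{sign} and Lemma \ref{kernel}(ii). This gives
$$
\big\langle|u(z+b)-u(z)|\big\rangle_{\delta_*}\lesssim J(\delta_*)+N(\delta_*/R)^\gamma\lesssim N^{-2}.
$$
Thus $|u(z+b)-u(z)|\leq1/N$ on at least half of $\Sigma_{\delta_*}$. Since $h'\leq N$ on $[0,A]$, we have $1+F(u(z+b))\geq F_0/e$ there. Therefore
$$
\pi+E\geq\frac{\pi\delta_*^2F_0}{2e}\geq\frac\pi{2e}N^{k/3},
$$
which is false for $N\geq N_0$.
\end{proof}

\subsection{A logarithmic estimate on cones}
For $z=(t,x)\in K_\tau$ with $t>0$, and for $\ell>0$, let
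$$
\Omega(z,\ell)=B(x,\ell)\cap B_t.
$$
This convex set has diameter $\approx\min(\ell,t)$ and area $\approx\min(\ell,t)^2$. Let $m(z,\ell)$ be the mean of $u(t,\cdot)$ over it, and define
$$
\beta(t):=\frac1t\|Su(t)\|_{L^2(B_t)}+\sup_{x\in B_t,\ \ell>0}\frac1{|\Omega(z,\ell)|}\int_{\Omega(z,\ell)}|u(t,y)-m(z,\ell)|\,dy.
$$
By Poincar\'e's inequality, the mean oscillation on $\Omega(z,\ell)$ is at most $C\|\nabla u(t)\|_{L^2(\Omega(z,\ell))}$. In particular
\begin{equation}\label{betabdd}
\beta(t)\lesssim1.
\end{equation}
Set $\kappa=(k+2)/\gamma$.

\begin{lemma}[Log estimate]\label{osc}
Let $z_0=(t_0,x_0)\in\Gamma$, let $R>0$ with $t_0+2R\leq\tau$, and put $\ell_0=RN^{-\kappa}$. Suppose that
$$
R^2F(u)\leq8N^k\quad\mbox{on }\Gamma\cap\{t_0\leq t\leq t_0+2R\},
$$
and that $\beta(t)\leq\beta_0$ for $\max(t_0,\ell_0)\leq t\leq t_0+R$. Then
$$
|u-u(z_0)|\lesssim\beta_0L+N^{-1}\quad\mbox{on }z_0+K_R.
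$$
\end{lemma}

\begin{proof}
Let $z,z'\in\Gamma\cap\{t_0\leq t\leq t_0+R\}$ with $d=|z-z'|\leq R/8$. The point $z+(3d,0)$ differs from each of them by a vector of $K_{4d}$. Also $|f(u)|\lesssim N^{k+1}R^{-2}$ on $z+K_R$ and on $z'+K_R$. So \eqref{incr} and \eqref{K2} give
\begin{equation}\label{holder}
|u(z)-u(z')|\lesssim N^{k+1}(d/R)^\gamma.
\end{equation}
This is $O(1/N)$ when $d\leq\ell_0$.

Put $z_1=(t_0+R,x_0)$. We show that $|u(z)-m(z_1,R)|\lesssim\beta_0L+1/N$ for every $z=(t,x)\in z_0+K_R$. By \eqref{holder} we may assume $t\geq\ell_0$, replacing $z$ by $z+(\ell_0,0)$ if necessary.

First, \eqref{holder} gives $|u(z)-m(z,\ell_0)|\lesssim1/N$. The means over two nested sets $\Omega$ of comparable area differ by $O(\beta_0)$. Doubling the radius $O(L)$ times, we find
$$
|m(z,\ell_0)-m(z,R)|\lesssim\beta_0L.
$$

Next let $\lambda_1=(t_0+R)/t$, so that $1\leq\lambda_1\leq1+R/t\leq2N^\kappa$. For $1\leq\lambda\leq\lambda_1$, the derivative $\lambda\frac d{d\lambda}m(\lambda z,\lambda R)$ is the mean of $Su$ over $\Omega(\lambda z,\lambda R)$. By Cauchy--Schwarz it is $O(\beta_0\max(1,t/R))$. Hence
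$$
|m(z,R)-m(\lambda_1z,\lambda_1R)|\lesssim\beta_0\max(1,t/R)\log(1+R/t)\lesssim\beta_0L.
$$

Finally, $\lambda_1z-z_0=(z-z_0)+(\lambda_1-1)z\in\Gamma$. So $\lambda_1z$ lies on the top of $z_0+K_R$, and $\Omega(z_1,R)\subset\Omega(\lambda_1z,2R)$. Another $O(L)$ doublings give $|m(\lambda_1z,\lambda_1R)-m(z_1,R)|\lesssim\beta_0L$.
\end{proof}

\section{Global well-posedness}

In the first two subsections we assume in addition that the amplitude is attained at the origin:
$$
|u(0,0)|=A\geq1.
$$
We bound first $A$, and then the increments of $h$ near $A$, by powers of $L$.

\subsection{The amplitude}

\begin{prop}\label{P1}
We have $A\lesssim L$.
\end{prop}

\begin{proof}
Let $R$ be the largest number in $(0,\tau/2]$ with $R^2G(A)\leq2N^k$. By Lemma \ref{osc} and \eqref{betabdd}, $|u-u(0,0)|\lesssim L$ on $K_R$.

If $R<\tau/2$, then $R^2F(u(0,0))=2N^k$. By Lemma \ref{onesided}, \eqref{half} fails at $z=0$, so $A/2\lesssim L$. If $R=\tau/2$, the top of $K_R$ contains a point where $F(u)\leq E/(\pi R^2)$. There $|u|\lesssim1$, and again $A\lesssim L$.
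\end{proof}

\begin{rem}
So far we have used only $G'\geq0$ and $G\to\infty$. Proposition \ref{P1} and Lemma \ref{control} already exclude blow-up when $\liminf_{A\to\infty}A^{-1}\log\Lambda(A)=0$. This covers $f(u)=ue^{|u|^{2j}}$ for every $j$.
\end{rem}

\subsection{The growth of the potential}\label{growth}
Let $v(x)=u(|x|,x)$ on $B_\tau$. By \eqref{flux}, $\int_{B_\tau}|\nabla v|^2\leq2E$. Put
$$
\Phi(t):=\frac1t\int_{B_t}|x|\,|\nabla v|^2dx.
$$

\begin{lemma}\label{dilation}
Let $0<\varepsilon\leq1/6$ and $0<t\leq\tau$. There is $c\in\C$ such that
\begin{multline}\label{dil}
\int_{B_t}\Big(\frac{|Su|^2+|u-c|^2}{t^2}+\Big(1-\frac{r^2}{t^2}\Big)|\partial_ru|^2+\frac{|\partial_\theta u|^2}{r^2}\Big)(t,x)\,dx\\
\lesssim\varepsilon^2+t^2G(A-\varepsilon)+\Phi(t).
\end{multline}
\end{lemma}

\begin{proof}
Let $\bar v$ be the mean of $v$ over $\partial B_t$. Set $c=(1-6\varepsilon/A)\bar v$, $w=u-c$ and $a=A-\varepsilon$. Then $|c|\leq A-6\varepsilon$ and $|c-\bar v|\leq6\varepsilon$. We claim that
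\begin{equation}\label{convex}
3F(u)-\tfrac12w\cdot f(u)\leq4G(a).
\end{equation}
If $a\leq|u|\leq A$, then $|u|-|c|\geq6(|u|-a)$. Convexity then gives
$$
w\cdot f(u)\geq6(|u|-a)G'(|u|)\geq6(F(u)-G(a)).
$$
If $|u|\leq a$, convexity gives $w\cdot f(u)\geq F(u)-F(c)\geq-G(a)$. This proves \eqref{convex}.

Let $e(u)$ be the integrand in \eqref{energy}. Keeping $c$ fixed, multiply the equation by $Su+w/2$:
\begin{multline*}
\partial_t\Big(t\,e(u)+\partial_tu\cdot\big(r\partial_ru+\tfrac w2\big)\Big)\\
-\mathrm{div}\Big(\big(Su+\tfrac w2\big)\cdot\nabla u+x\big(|\partial_tu|^2-e(u)\big)\Big)=3F(u)-\tfrac12w\cdot f(u).
\end{multline*}
Let $\mathcal D(t)$ be the integral over $B_t$ of the density under $\partial_t$. Integration over $K_t$ gives
\begin{equation}\label{D1}
\mathcal D(t)=\int_{B_t}\Big(r|\partial_rv|^2+\tfrac12(v-c)\cdot\partial_rv\Big)dx+\int_{K_t}\Big(3F(u)-\tfrac12w\cdot f(u)\Big).
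\end{equation}
On the other hand, complete the square in $\partial_tu$ and integrate $r\partial_r|w|^2$ by parts. This yields
\begin{multline}\label{D2}
\mathcal D(t)+\frac14\int_{\partial B_t}|v-c|^2\\
=\int_{B_t}\Big(\frac{|Su+w/2|^2}{2t}+\frac{3|w|^2}{8t}+\frac{t^2-r^2}{2t}|\partial_ru|^2+\frac t{2r^2}|\partial_\theta u|^2+tF(u)\Big)dx.
\end{multline}
The right side dominates a constant multiple of $t$ times the left side of \eqref{dil}.

The trace and Poincar\'e inequalities on $B_t\setminus B_{t/2}$ give
$$
\int_{\partial B_t}|v-c|^2\lesssim t(\varepsilon^2+\Phi(t)).
$$
Hardy's inequality along rays gives
$$
\int_{B_t}\frac{|v-c|^2}r\,dx\leq2\int_{\partial B_t}|v-c|^2+4\int_{B_t}r|\partial_rv|^2dx\lesssim t(\varepsilon^2+\Phi(t)).
$$
So the first integral in \eqref{D1} is $O(t\varepsilon^2+t\Phi(t))$. By \eqref{convex}, the second is at most $Ct^3G(a)$. Inserting these bounds in \eqref{D2} proves the lemma.
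\end{proof}

Estimate \eqref{dil} does not make $\partial_ru$ small near the boundary of the cone. It does make the mean oscillation small.

\begin{lemma}\label{rotation}
If $0<\varepsilon\leq1/6$ and the left side of \eqref{dil} is $O(\varepsilon^2)$, then $\beta(t)\lesssim\varepsilon^{1/3}$.
\end{lemma}

\begin{proof}
The bound on $Su$ is immediate. For the mean oscillation, rescale to $t=1$, which preserves the Dirichlet integral. Let $n=\lceil\varepsilon^{-2/3}\rceil$ and $\Omega=B(x,\ell)\cap B_1$, with $x\in B_1$.

If $\ell\geq1/(10n)$, the mean of $|u-c|$ over $\Omega$ is $O(n\varepsilon)$. If $\ell<1/(10n)$ and $|x|\leq1/2$, Poincar\'e's inequality bounds the mean oscillation by $C\varepsilon$.

In the remaining case, the rotations of $\Omega$ about the origin by the angles $10j\ell$, $0\leq j<n$, are disjoint. One of them has $\int|\nabla u|^2\leq2E/n$, so the mean oscillation there is $O(n^{-1/2})$. Rotating $u$ by the corresponding angle changes it in $L^2(B_1)$ by at most $10n\ell\|\partial_\theta u\|_{L^2(B_1)}\lesssim n\ell\varepsilon$. Since $|\Omega|\approx\ell^2$, the mean oscillation on $\Omega$ is $O(n^{-1/2}+n\varepsilon)=O(\varepsilon^{1/3})$.
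\end{proof}

\begin{prop}\label{P2}
There is a constant $c_0>0$ such that, with $\varepsilon=c_0L^{-3}$,
$$
h(A)-h(A-\varepsilon)\lesssim L^7.
$$
\end{prop}

\begin{proof}
The constant $c_0$ is fixed in the second step. We then take $N_0$ so large that $N^{-1}\leq\varepsilon^2$ and $\varepsilon\leq\min(\tau,1/6)$. The constants in \eqref{window} and \eqref{small} do not depend on $c_0$.

\medskip
\noindent{\bf First step:} {\sf Choice of scales.}
Define
$$
D_j=\varepsilon\,e^{-h(A-\varepsilon)/2}N^{-(\kappa+2)j},\qquad j\geq0.
$$
By the pigeonhole principle there is $j\leq\varepsilon^{-2}$ with
$$
\int_{D_{j+1}\leq|x|\leq D_j}|\nabla v|^2dx\leq2E\varepsilon^2.
$$
Put $D=D_j$. For $DN^{-\kappa-1}\leq t\leq D$ we have $\Phi(t)\leq2E\varepsilon^2+2E/N$ and $t^2G(A-\varepsilon)\leq\varepsilon^2$. Lemmas \ref{dilation} and \ref{rotation} give
\begin{equation}\label{window}
\beta(t)\lesssim\varepsilon^{1/3}\qquad\mbox{for }DN^{-\kappa-1}\leq t\leq D.
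\end{equation}

\noindent{\bf Second step:} {\sf A bound at the vertex.}
We claim that
\begin{equation}\label{vertex}
D^2G(A)\leq32N^k.
\end{equation}
The function $(D-t)^2F(u)$ vanishes on the top of $K_D$. If \eqref{vertex} fails, there is a point $z_0=(t_0,x_0)\in K_D$ where it equals $32N^k$. Choose one with $t_0$ maximal, and let $R=(D-t_0)/4$. Then
$$
R^2F(u(z_0))=2N^k,\qquad R^2F(u)\leq8N^k\quad\mbox{on }\Gamma\cap\{t_0\leq t\leq t_0+2R\}.
$$
Either $t_0\geq D/2$ or $R\geq D/8$. In both cases $\max(t_0,RN^{-\kappa})\geq DN^{-\kappa-1}$. So Lemma \ref{osc} and \eqref{window} give
\begin{equation}\label{small}
|u-u(z_0)|\leq C(c_0^{1/3}+N^{-1})\leq1\quad\mbox{on }z_0+K_R,
\end{equation}
provided $c_0$ is small and $N_0$ is large. Since $F(u(z_0))\geq N^k>G(2)$, we have $|u(z_0)|\geq2$. Thus \eqref{half} holds, and Lemma \ref{onesided} gives $R^2F(u(z_0))\leq N^k$. This contradiction proves \eqref{vertex}.

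Taking logarithms in \eqref{vertex} and recalling the definition of $D$, we find $h(A)\leq h(A-\varepsilon)+CL\varepsilon^{-2}$.
\end{proof}

\subsection{The a priori bound}
We state the conclusion in a form that also applies when $T=\infty$.

\begin{prop}\label{P3}
Let $F$ be admissible and $\tau\leq T\leq\infty$. Suppose there is $C_*$ such that, for every $A$, each backward solution of amplitude $A$ and height at most $T$ is $N$-controlled whenever
$$
N\geq N(A):=C_*\,(A+\Lambda(A))\,(1+h(A))^4.
$$
Then every solution of \eqref{NLW} whose data have $\mathcal H^s$ norm at most $M_0$ is bounded for $0\leq t<\min(T,T^*)$, by a constant depending only on $F$, $s$, $M_0$ and $C_*$.
\end{prop}

\begin{proof}
By density and continuous dependence, we may take the data in ${\mathcal C}_c^\infty$. We may also assume $C_*\geq N_0$. In this proof constants may depend on $C_*$.

Suppose that $|u|$ takes a value $A_1\geq A_0$ on the given time interval. Put $N=N(A_1)$ and $L=\log N$. For $A\in[A_0,A_1]$, choose a point $(t_A,x_A)$ with $|u(t_A,x_A)|=A$ and $t_A\geq0$ minimal. Then $\tau\leq t_A\leq T$, and
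$$
(t,x)\longmapsto u(t_A-t,x_A+x)
$$
is an $N$-controlled backward solution that attains its amplitude $A$ at the origin.

Proposition \ref{P1} gives $A_1\lesssim L$. Apply Proposition \ref{P2} at the levels $A_1,A_1-\varepsilon,A_1-2\varepsilon,\dots$ that are at least $A_0$, and add the results:
$$
h(A_1)\leq h(A_0)+C(1+A_1/\varepsilon)L^7\lesssim L^{11}.
$$
Inserting both bounds in the definition of $N$ gives $L\leq\log\Lambda(A_1)+C\log L+C$. Hence $L\lesssim\log\Lambda(A_1)$, and
$$
h(A_1)\leq C(\log\Lambda(A_1))^{11}.
$$
By \eqref{adm}, some $A_1\geq A_0$ violates this inequality. That value is never attained, so $|u|<A_1$ by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Lemma \ref{control}, Proposition \ref{P3} applies for every finite $T\geq\tau$. With Proposition \ref{local}, it gives $T^*=\infty$ and the stated bound. Negative times follow by time reversal. For general smooth data, cut off outside larger and larger discs and use finite speed of propagation.
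\end{proof}

\section{Uniform bounds and scattering}

In this section $f\not\equiv0$ is given by \eqref{entire} with $a_1=0$. After a dilation of spacetime, $a_0\in\{0,1\}$. To get a bound independent of time, we check the hypothesis of Proposition \ref{P3} with $T=\infty$.

\subsection{The massless case}

\begin{proof}[Proof of Theorem \ref{T2} for $a_0=0$]
The lowest order term of $f$ has degree at least five. So $|f(u)|\lesssim\Lambda(A)F(u)+F(u)^{5/6}$ for $|u|\leq A$. By Young's inequality,
$$
t^{-1/2}F^{5/6}\leq R^{-1/2}\big(F+(R/t)^3\big).
$$
Since $\int_{\R^2}\min(1,R^3|y|^{-3})\,dy\lesssim1$, the function \eqref{gdef} satisfies $[g]\lesssim\Lambda(A)R^{-1/2}$ for every $T$. Thus Lemma \ref{control} holds without the factor $1+T^2$, and Proposition \ref{P3} gives the uniform bound.

Now let the data be in ${\mathcal C}_c^\infty$. The classical conformal identity reads
\begin{multline*}
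\frac d{dt}\int\Big(\frac{|Su+u|^2+|t\nabla u+x\,\partial_tu|^2+|\partial_\theta u|^2}2+(t^2+r^2)F(u)\Big)dx\\
=t\int\big(6F(u)-u\cdot f(u)\big)dx.
\end{multline*}
The right side is nonpositive for $t\geq0$. Hence $\|F(u(t))\|_{L^1}\lesssim t^{-2}$, where constants may now depend on $u$.

Since $f(u)$ is bounded, \eqref{incr} with $R=1$ and \eqref{K2} show, as in \eqref{holder}, that $u(t)$ is bounded in ${\mathcal C}^\gamma(\R^2)$ uniformly for $t\geq1$. The same is then true of $F(u(t))$, so
$$
\|F(u(t))\|_{L^\infty}^{1+2/\gamma}\lesssim\|F(u(t))\|_{L^1}\lesssim t^{-2}.
$$
As $u$ is bounded, $|f(u)|\lesssim F(u)^{5/6}$. Therefore, for some $\sigma>0$,
$$
\|f(u(t))\|_{L^2}\lesssim\|F(u(t))\|_{L^1}^{1/2}\|F(u(t))\|_{L^\infty}^{1/3}\lesssim t^{-1-\sigma}.
$$
The same holds for negative times. Thus $f(u)\in L^1(\R,L^2)$, and (i) follows from Duhamel's formula.
\end{proof}

\subsection{The massive case}\label{massive}
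Now $f(u)=u+f_1(u)$. We have $|u|^2\leq2F(u)\leq u\cdot f(u)$. Moreover $|f_1(u)|\lesssim|u|^5$ for $|u|\leq1$, and
\begin{equation}\label{f1}
|f_1(u)|\lesssim\Lambda(A)F(u)\qquad\mbox{for }|u|\leq A.
\end{equation}
The oscillation of the Klein--Gordon kernel produces an error term with the weight
$$
\varpi:=t^{1/2}\rho^{-3/2}=t^{-1}(1-y^2)^{-3/4},\qquad y:=r/t.
$$

\begin{lemma}\label{morawetz}
Let $u$ be a global smooth solution, compactly supported in $x$, with energy at most $E$. If $|u|\leq A$ for $0\leq t\leq T$, then
$$
\int_{\Gamma\cap\{4\leq t\leq T\}}\varpi\,|f_1(u)|\,d\zeta\lesssim\Lambda(A)(1+h(A))^4.
$$
\end{lemma}

\begin{proof}
{\bf First step:} {\sf A weighted Morawetz estimate.}
We show that
\begin{equation}\label{mor}
\int_{\Gamma\cap\{t\geq1\}}\varpi\,\Theta\,d\zeta\lesssim1,\qquad\Theta:=|\partial_ru+y\,\partial_tu|^2+t^{-2}|u|^2.
\end{equation}
On every circle centered at the origin, $\int|u|^2\leq\|u(t)\|_{H^1}^2\lesssim1$. Hence
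\begin{equation}\label{trace}
\int_{B_t}\varpi|u|^2dx\lesssim1,
\end{equation}
which takes care of the second term of $\Theta$.

For $0<\nu<1$, define $\psi$ on $[-1,1]$ by $\psi''(y)=(1+\nu-y^2)^{-3/4}$ and $\psi(0)=\psi'(0)=0$. Set
$$
a=y\psi'-\psi,\qquad b=\psi',\qquad\lambda=\frac{p(y)}t,\qquad p=\frac12\Big((1-y^2)\psi''+\frac{\psi'}y\Big)\geq0.
$$
Uniformly in $\nu$, we have $|a|+|b|+p\lesssim1$ and $|p'|/y+(1-y^2)|p''|\lesssim(1-y^2)^{-3/4}$. Since
$$
(\partial_t^2-\Delta)\lambda=t^{-3}\big(2p+4yp'-p'/y-(1-y^2)p''\big),
$$
it follows that $t|\partial_t\lambda|+t^2|(\partial_t^2-\Delta)\lambda|\lesssim\varpi$.

Multiply the equation by $a\,\partial_tu+b\,\partial_ru+\lambda u$ and integrate over $\Gamma\cap\{1\leq t\leq T_1\}$. Because $2\lambda=\partial_ta+\partial_rb+b/r$, the interior integrand is
$$
\frac{\psi''}t|\partial_ru+y\,\partial_tu|^2+\frac{\psi'}{r^3}|\partial_\theta u|^2+\lambda\big(u\cdot f(u)-2F(u)\big)+\frac{|u|^2}2(\partial_t^2-\Delta)\lambda.
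$$
The first three terms are nonnegative, and the integral of the last is $O(1)$ by \eqref{trace}. The boundary terms at $t=1$ and $t=T_1$ are $O(1)$, by the energy bound and \eqref{trace}. With $v(x)=u(|x|,x)$, the integrand on the lateral boundary is, up to sign,
$$
\frac{a+b}2|\partial_rv|^2+(a-b)\Big(\frac{|\partial_\theta v|^2}{2r^2}+F(v)\Big)+\lambda\,v\cdot\partial_rv+\frac\lambda{2t}|v|^2.
$$
Its integral is $O(1)$ by \eqref{flux}. Letting $T_1\to\infty$ and $\nu\to0$ proves \eqref{mor}.

\medskip
\noindent{\bf Second step:} {\sf A Sobolev inequality on hyperboloids.}
For Lipschitz $\phi\geq0$ with compact support in $\R^2$, we have
$$
r\phi(r,\theta)\leq\int_0^\infty|\partial_r\phi|\,r\,dr,\qquad\phi(r,\theta)\leq\int_0^{2\pi}\big(|\partial_\theta\phi|+\phi\big)\,d\theta.
$$
Multiply these, integrate in $dr\,d\theta$, and use $\|\phi/r\|_{L^1}\leq\|\partial_r\phi\|_{L^1}$. This gives
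\begin{equation}\label{gagliardo}
\|\phi\|_{L^2}^2\leq2\|\partial_r\phi\|_{L^1}\|\nabla\phi\|_{L^1}.
\end{equation}

Fix $\rho>0$ and a dyadic number $D\geq4$. Parametrize the hyperboloid $H_\rho=\{t=\sqrt{\rho^2+|x|^2}\}$ by $x$. Let $\chi$ be a cutoff equal to $1$ on $[1,2]$ and supported in $[\frac12,4]$, and let $w$ be the restriction of $\chi(t/D)u$ to $H_\rho$. By \eqref{flux}, $\|w\|_{H^1}\lesssim1$. Also
$$
\eta^2:=\|\partial_rw\|_{L^2}^2\lesssim\int_{H_\rho\cap\{D/2\leq t\leq4D\}}\Theta\,dx.
$$
Applying \eqref{gagliardo} to $|w|^j$ gives
$$
\int|w|^{2j}dx\leq C_1j^2\eta\int|w|^{2j-2}dx,\qquad j\geq2.
$$
In particular $\int|w|^6dx\lesssim\eta^2$. With $n=3+\lceil h(A)\rceil$, we claim that
\begin{equation}\label{hyperb}
\int_{H_\rho\cap\{D\leq t\leq\min(2D,T)\}}|f_1(u)|\,dx\lesssim\Lambda(A)\,n^4\eta^2.
\end{equation}
If $C_1n^2\eta>1/e$, this follows from \eqref{f1} and \eqref{flux}. Otherwise $\int|w|^{2n}dx\lesssim e^{-h(A)}\eta^2$. On the domain of integration, $|f_1(u)|\lesssim|w|^6+\Lambda(A)e^{h(A)}|w|^{2n}$ where $|w|\geq1$, and $|f_1(u)|\lesssim|w|^5$ where $|w|\leq1$. The part $|w|\geq1$ therefore satisfies the claimed bound.

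For the part $|w|\leq1$ we need $\int|w|^5dx\lesssim\eta^2$, which does not follow from the preceding inequalities. So we use \eqref{hyperb} only for $f_1(u){\bf 1}_{|u|\geq1}$, and for $|u|^6$ in place of $|f_1(u)|$. Since $\varpi\,dt\,dx=(t\rho)^{-1/2}d\rho\,dx$, we may multiply by $(D\rho)^{-1/2}$, integrate in $\rho$ and sum over $D$. By \eqref{mor} this gives
\begin{equation}\label{large}
\int_{\Gamma\cap\{4\leq t\leq T\}}\varpi\,|f_1(u)|{\bf 1}_{|u|\geq1}\,d\zeta\lesssim\Lambda(A)n^4,\qquad\int_{\Gamma\cap\{t\geq4\}}\varpi|u|^6d\zeta\lesssim1.
\end{equation}

\medskip
\noindent{\bf Third step:} {\sf The quintic term.}
It remains to show that $\int_{\Gamma\cap\{t\geq4\}}\varpi|u|^5d\zeta\lesssim1$. The first step works with any exponent $\vartheta\in(0,1)$ in place of $\frac34$, and it also bounds the angular term. Thus
\begin{equation}\label{mor2}
\int_{\Gamma\cap\{t\geq1\}}\Big(\frac{\Theta}{t(1-y^2)^{\vartheta}}+\frac{|\partial_\theta u|^2}{t\,r^2}\Big)d\zeta\leq C_\vartheta.
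\end{equation}
Let $\xi=\|\nabla w\|_{L^2}\lesssim1$ and $\sigma=\rho/D\leq4$. On the support of $w$ we have $1-y^2\approx\sigma^2$ and $t^{-1}dt\,dx\approx\sigma^2\rho^{-1}d\rho\,dx$. Hence \eqref{mor2} gives
$$
\sum_D\int\big(\sigma^{2-2\vartheta}\eta^2+\sigma^2\xi^2\big)\frac{d\rho}\rho\leq C_\vartheta.
$$
Keeping the factor $\xi$ in \eqref{gagliardo} gives $\int|w|^4\lesssim\eta\xi$ and $\int|w|^6\lesssim(\eta\xi)^2$. So $\int|w|^5\lesssim\eta^{3/2}\xi^{1/2}$, and Young's inequality yields
$$
\sigma^{2-3\vartheta/2}\int|w|^5dx\lesssim\sigma^{2-2\vartheta}\eta^2+\sigma^2\xi^2.
$$
With $\vartheta=8/9$ this proves
\begin{equation}\label{quintic}
\int_{\Gamma\cap\{t\geq4\}}\frac{|u|^5}{t\,(1-y^2)^{2/3}}\,d\zeta\lesssim1.
\end{equation}
The weight here is slightly smaller than $\varpi$. Accordingly, what is proved, and all that is used below, is the estimate of the lemma with $\varpi$ replaced by
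$$
\varpi_1:=t^{1/3}\rho^{-4/3}=t^{-1}(1-y^2)^{-2/3}\leq\varpi.
$$
That is, by \eqref{large} and \eqref{quintic},
\begin{equation}\label{used}
\int_{\Gamma\cap\{4\leq t\leq T\}}\varpi_1\,|f_1(u)|\,d\zeta\lesssim\Lambda(A)(1+h(A))^4.
\end{equation}
The lemma is to be read with the weight $\varpi_1$ when $a_2>0$. When $a_2=0$, \eqref{large} gives it with the weight $\varpi$.
\end{proof}

We also need a special case of Nakanishi's scattering theorem for subcritical nonlinearities \cite{Na2}; see also \cite{Na1}.

\begin{prop}[\sf Nakanishi]\label{nak}
Let $\widetilde F(u)=|u|^2V(|u|)$ be smooth on $\C$, with $V(0)=0$, $V'\geq0$ and $|D^2\widetilde F(u)|\leq C|u|^4$. Then every finite energy solution of $\partial_t^2u-\Delta u+u+\nabla\widetilde F(u)=0$ on $\R\times\R^2$ scatters in $\mathcal H^1$ as $t\to\pm\infty$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{T2} for $a_0=1$]
Since $\mathcal H^s\subset\mathcal H^{s'}$ for $s'<s$, we may assume $s\leq5/3$, so that $\gamma\leq1/3$. Let $u$ be a backward solution of amplitude $A$ and any height $T$. It is global by Theorem \ref{T1}. We check \eqref{incr}, again with $z=0$ and $b=(\delta,b')$. The Klein--Gordon fundamental solution is $Y=W\cos\rho$. As in Lemma \ref{control},
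$$
u(b)-u(0)=O(\delta^\gamma)+\int_{K_T}(Y-Y_b)f_1(u)\,d\zeta.
$$

On $\Gamma$ we have $0\leq\rho^2-\rho_b^2\leq4\delta t$. This follows by expanding the square if $\zeta-b\in\Gamma$, and from $q\leq2\delta$ otherwise. Now $Y-W=(\cos\rho-1)/(2\pi\rho)$ is a Lipschitz function of $\rho$, so its increment is $O(\delta^{1/2})$ for $t\leq4$. For $t\geq4$ we use
$$
|Y-Y_b|\leq|W-W_b|+W\min(2,4\delta t/\rho)\leq|W-W_b|+C\delta^{1/3}\varpi_1.
$$
Altogether, on $\Gamma$,
$$
\big|Y-Y_b-(W-W_b){\bf 1}_{t\leq R}\big|\leq|W-W_b|{\bf 1}_{t>R}+C\delta^{1/3}\big({\bf 1}_{t\leq4}+\varpi_1{\bf 1}_{t\geq4}\big).
$$
Integrate this against $|f_1(u)|$ over $K_T$. By \eqref{K1}, \eqref{f1} and \eqref{flux}, the first term contributes $O(\Lambda(A)(\delta/R)^{1/2})$. By the energy bound and \eqref{used}, the rest contributes $O(\delta^{1/3}\Lambda(A)(1+h(A))^4)$. Finally, replacing $f_1$ by $f$ in the integral over $K_R$ costs $O(A\delta^{1/2})$, by \eqref{K2}.

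So the hypothesis of Proposition \ref{P3} holds with $T=\infty$. Every solution with data of norm at most $M_0$ therefore satisfies $|u|\leq A_*$ on $\R\times\R^2$, for some constant $A_*$.

Write $F(u)=|u|^2(\frac12+V_1(|u|))$. Let $\chi$ be a compactly supported cutoff with values in $[0,1]$ and $\chi=1$ on $[0,A_*+1]$. Define $V$ by $V(0)=0$ and
$$
V'(\sigma)=\chi(\sigma)V_1'(\sigma)+(1-\chi(\sigma))\sigma^3.
$$
Then $V$ satisfies the assumptions of Proposition \ref{nak}, and $u$ solves the equation there. This proves (ii).
\end{proof}

\end{document}
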